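\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cH{{\mathcal H}}
\def\cK{{\mathcal K}}
\def\cL{{\mathcal L}}
\def\cM{{\mathcal M}}
\def\cP{{\mathcal P}}
\def\cQ{{\mathcal Q}}
\def\F{\mathbb{F}}
\def\K{\mathbb{K}}
\def\PP{\mathbb{P}}
\def\E{\mathbb{E}}
\def\eps{\varepsilon}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Character Sums over Small Sets]{Character Sums over Three or More Arbitrary Sets below the Square Root}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\chi$ be a nontrivial multiplicative character of $\F_q$, where $q=p^n$.
We study sums of $\chi(a_1+\dots+a_k)$ with variables from arbitrary sets,
when the characteristic $p$ is fixed and large enough. For $k=3$ and odd $n$
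we obtain a power saving when two sets have size $q^{1/2-\delta}$ and the third
has size $q^{\eps}$. For a sufficiently large fixed $k$ and every $n\ge 2$ we
obtain a power saving when each set is $q^\eps$ times larger than the largest
proper subfield, which is the optimal range. For prime $n$ this proves the
$k$-fold form of the Paley graph conjecture.
\end{abstract}

\maketitle

\section{Introduction}

Let $q=p^n$ be a power of a prime $p$ and let $\chi$ be a nontrivial
multiplicative character of $\F_q$, with $\chi(0)=0$. Given sets
$\cA_1,\ldots,\cA_k\subseteq\F_q$ and complex weights $\alpha_i$ with
$|\alpha_i|\le 1$, we put
$$
S(\cA_1,\ldots,\cA_k)=\frac{1}{\#\cA_1\cdots\#\cA_k}
\sum_{a_i\in\cA_i}\alpha_1(a_1)\cdots\alpha_k(a_k)\,\chi(a_1+\dots+a_k).
$$
The trivial bound is $|S|\le 1$. We say that there is a {\it power saving\/}
if $S=O(q^{-\kappa})$ for some fixed $\kappa>0$.

The Paley graph conjecture, see~\cite{ChGo,Zuck}, predicts a power saving for
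$k=2$, prime $q$ and any sets of size at least $q^\eps$. The bound of
Karatsuba~\cite{Kar} gives one when
\begin{equation}
\label{eq:Kar range}
\#\cA_1\ge q^{1/2+\eps}\qquad\text{and}\qquad \#\cA_2\ge q^{\eps}.
\end{equation}
Further summands can only make the problem easier, but the exponent $1/2$
has remained an obstacle. For $k=3$ and prime $q$, Hanson~\cite{Han} has shown
that the unweighted sums are $o(1)$ when
\begin{equation}
\label{eq:Han range}
\min\{\#\cA_1,\#\cA_2,\#\cA_3\}\ge c\,q^{1/2}
\end{equation}
with any fixed $c>0$.

Smaller exponents are known for sets with additive structure. In prime fields,
sets of small doubling are treated in~\cite{Chang,SchShk,ShkVol}. In extension
fields, Sawin and Shusterman~\cite{SaSh} treat the subspaces formed by
polynomials of small degree in a generator. For arbitrary sets,
Cochrane~\cite{Coch} has recently improved a result of Hanson and
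Petridis~\cite{HaPe} by showing that for prime $q$ the unweighted sums satisfy
$|S(\cA_1,\cA_2)|<1$ once both sets have at least $10q^{2/5}$ elements.
However, we know of no published bound $S=o(1)$ for arbitrary sets of size
$q^{1/2-\delta}$, with $k$ and $\delta>0$ fixed.

Here we obtain such bounds, with a power saving, for fixed large $p$ and
$n\to\infty$. Theorem~\ref{thm:three} covers three sets with
$$
\#\cA_1,\ \#\cA_2\ge q^{1/2-\delta}\qquad\text{and}\qquad\#\cA_3\ge q^\eps
$$
for all odd $n$, which goes beyond the exponent in~\eqref{eq:Kar range}
and~\eqref{eq:Han range}. Theorem~\ref{thm:many} covers a bounded number of
sets with
$$
\#\cA_i\ge q_0q^{\eps},
$$
where $q_0$ is the size of the largest proper subfield of $\F_q$. For prime $n$
we have $q_0=p$, so this is the whole range of the Paley graph conjecture.
We stress that our results say nothing about two summands, about prime fields,
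or about small characteristic.

We first reduce the problem to sums over $\F_p$-subspaces. For this we use the
polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and
Tao~\cite{GGMT} in a flattening argument of the type used by Bourgain and
Gamburd~\cite{BoGa}. The idea of passing from subspaces to more general sets
through theorems of Freiman type is known in the theory of extractors,
see~\cite{BSRZ,ChLi}. For subspaces we follow the principle of~\cite{SaSh} that
a large ground field absorbs an exponential number of Frobenius eigenvalues.
We bound the eigenvalues themselves over extensions of $\F_q$, where the
character splits into $n$ factors and the Cauchy inequality becomes effective.

Throughout, $n\ge 2$ and $0<\eps<1$. Thus $q_0=p^{n/r}$, where $r$ is the least
prime divisor of $n$. Both $X\ll Y$ and $X=O(Y)$ mean that $|X|\le CY$, where,
unless we say otherwise, $C$ depends only on $p$ and $\eps$. The symbol $\E$
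denotes an average. Norms $\|f\|_1$, $\|f\|_2$ and additive convolutions $f*g$
are taken with respect to the counting measure. A subspace of $\F_q$ always
means an $\F_p$-subspace.

\section{Consequences of the Weil Bound}

In this section $\K$ is any finite field. We use the Weil bound in the following
form, see~\cite[Theorem~11.23]{IwKow}.

\begin{lem}
\label{lem:Weil}
Let $\chi$ be a character of $\K^*$ of order $t\ge2$. Suppose that $F\in\K[X]$
has $D$ distinct roots, and that one of them has multiplicity not divisible
by $t$. Then
$$
\Bigl|\sum_{x\in\K}\chi(F(x))\Bigr|\le (D-1)(\#\K)^{1/2}.
$$
\end{lem}

For $M\ge1$, let $\cM(M)$ be the set of functions $\mu:\F_q\to\mathbb C$ with
$$
\|\mu\|_1\le1\qquad\text{and}\qquad\|\mu\|_\infty\le 1/M.
$$
We need a weighted version of the bound of Karatsuba~\cite{Kar}; for the
unweighted version over $\F_q$ see~\cite[Lemma~2]{Shp}.

\begin{lem}
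\label{lem:Kar}
Let $\lambda\in\cM(M)$, let $\cC\subseteq\F_q$ be nonempty and let
$|\alpha|\le1$. For any integer $h\ge1$,
$$
\sum_{x\in\F_q}\lambda(x)\,\E_{c\in\cC}\,\alpha(c)\chi(x+c)
\ll\left(\frac{q(\#\cC)^{-h}+q^{1/2}}{M}\right)^{1/2h},
$$
where the implied constant depends only on $h$.
\end{lem}

\begin{proof}
By the H\"older inequality, the $2h$th power of the absolute value of the left
side is at most $M^{-1}\sum_x|\E_c\,\alpha(c)\chi(x+c)|^{2h}$. We expand the
power. There are $O((\#\cC)^h)$ tuples in $\cC^{2h}$ in which no element occurs
exactly once, and for these we bound the sum over $x$ by $q$. For all other
tuples Lemma~\ref{lem:Weil} applies.
\end{proof}

The Gowers norm of a function $F$ on a finite abelian group is defined by
$$
\|F\|_{U^s}^{2^s}=\E_{x,h_1,\ldots,h_s}\,\Delta_{h_1}\cdots\Delta_{h_s}F(x),
\qquad \Delta_hF(x)=F(x+h)\overline{F(x)}.
$$
If $\chi$ is a nontrivial character of $\K^*$, then
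\begin{equation}
\label{eq:Gowers}
\|\chi\|_{U^s}\ll(\#\K)^{-1/2^{s+1}},
\end{equation}
with an implied constant depending only on $s$. Indeed, the $2^s$ subset sums
of $h_1,\ldots,h_s$ are distinct for all but $O((\#\K)^{s-1})$ tuples, and then
Lemma~\ref{lem:Weil} applies to the sum over $x$.

We say that linear forms $L_1,\ldots,L_N$ have {\it type\/} $(m,s)$, where
$s\ge1$, if there is a partition $\{1,\ldots,N\}=I_0\cup\dots\cup I_s$ with
$\#I_0=m$ such that, for each $g=1,\ldots,s$, the forms $L_i$ with
$i\in I_0\cup I_g$ are linearly independent. The next statement is a case of
the generalised von Neumann inequality, see~\cite{Gow,GrTao}.

\begin{lem}
\label{lem:vN}
Let $L_1,\ldots,L_N$ be linear forms of type $(m,s)$ on a finite dimensional
$\K$-space $W$. For any functions $f_i:\K\to\mathbb C$ with $|f_i|\le1$,
$$
\Bigl|\E_{w\in W}\prod_{i=1}^Nf_i(L_i(w))\Bigr|\le\prod_{i\in I_0}\|f_i\|_{U^s}.
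$$
\end{lem}

\begin{proof}
Put $\pi_g=(L_i)_{i\in I_g}$ and $F_g=\bigotimes_{i\in I_g}f_i$. For $g\ge1$ the
map $(\pi_0,\pi_g)$ is onto, so there is a linear map
$u_g:\K^{I_0}\to\ker\pi_g$ such that $\pi_0u_g$ is the identity. We replace $w$
by $w+u_1(h_1)+\dots+u_s(h_s)$ and average over $h_1,\ldots,h_s\in\K^{I_0}$.
For $g\ge1$ the factor $F_g$ does not depend on $h_g$, while the remaining
factor is $F_0(\pi_0(w)+h_1+\dots+h_s)$. We apply the Cauchy inequality $s$
times, where the $g$th application doubles $h_g$ and removes all copies of $F_g$.
This bounds the average by $\|F_0\|_{U^s}=\prod_{i\in I_0}\|f_i\|_{U^s}$.
\end{proof}

\section{Sets of Large Additive Energy}

Let $E(\cA)$ be the number of solutions of $a_1+a_2=a_3+a_4$ in $\cA\subseteq\F_q$,
and let $K\ge2$. If $E(\cA)\ge(\#\cA)^3/K$, then the
Balog--Szemer\'edi--Gowers theorem, see~\cite[Section~2.5]{TaoVu}, gives
$\cA'\subseteq\cA$ with $\#\cA'\ge K^{-O(1)}\#\cA$ and
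$\#(\cA'+\cA')\le K^{O(1)}\#\cA'$. By the main theorem of~\cite{GGMT}, a nonempty
set $\cB\subseteq\F_q$ with $\#(\cB+\cB)\le K\#\cB$ is covered by $K^{O(1)}$
cosets of a subspace of size at most $\#\cB$, where the exponent depends only
on $p$. Together these results give the following.

\begin{lem}
\label{lem:PFR}
There is $C=C(p)$ with the following property. If $\cA\subseteq\F_q$ is nonempty,
$K\ge2$ and $E(\cA)\ge(\#\cA)^3/K$, then there is a subspace $V$ with
$\#V\le\#\cA$ such that some coset of $V$ contains at least $K^{-C}\#\cA$
elements of $\cA$.
\end{lem}

\section{Linear Independence of Conjugates on a Subspace}

We write $\ord P=i$ if $P$ is an additive polynomial of degree $p^i$. A nonzero
additive polynomial with $\ord P<d$ cannot vanish on a subspace $V$ of dimension
$d$. Hence any $d$ consecutive functions $v\mapsto v^{p^i}$ are linearly
independent on $V$. We need the same property for two short blocks of
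consecutive exponents.

\begin{lem}
\label{lem:blocks}
Let $V\subseteq\F_q$ be a subspace with $\#V\ge q_0q^\eps$. Let $m$ and $a$ be
integers with $1\le m\le\eps^2n/10$ and $m\le a\le n-m$. Then the $2m$ functions
$$
v\mapsto v^{p^i},\qquad i\in\{0,\ldots,m-1\}\cup\{a,\ldots,a+m-1\},
$$
on $V$ are linearly independent over $\F_q$.
\end{lem}

\begin{proof}
Let $d=\dim V$, so that $d\ge(1/r+\eps)n$. Suppose that
\begin{equation}
\label{eq:rel}
P(v)=Q(v^{p^a}),\qquad v\in V,
\end{equation}
for additive polynomials $P,Q\in\F_q[X]$ of degree less than $p^m$, not both zero.
Since $m\le d$, neither of them is zero. Put $t=\ord P-\ord Q$, so $|t|<m$.

We claim that for each $j\ge1$ there are nonzero additive polynomials $P_j,Q_j$
with $\ord P_j,\ord Q_j<jm$ such that
\begin{equation}
\label{eq:rel j}
\ord P_j-\ord Q_j=jt\qquad\text{and}\qquad P_j(v)=Q_j(v^{p^{ja}}),\quad v\in V.
\end{equation}
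Assume this for some $j$. Raising~\eqref{eq:rel} to the power $p^{ja}$ gives
$\widetilde P(v^{p^{ja}})=\widetilde Q(v^{p^{(j+1)a}})$, where
$\ord\widetilde P=\ord P$ and $\ord\widetilde Q=\ord Q$. As in the work of
Ore~\cite{Ore}, there are nonzero additive polynomials $R,R'$ with
$$
R\circ Q_j=R'\circ\widetilde P,\qquad \ord R\le\ord P,\qquad\ord R'\le\ord Q_j,
$$
because this is a homogeneous linear system in their coefficients with more
unknowns than equations. Then $\ord R-\ord R'=\ord P-\ord Q_j$, and the
polynomials $P_{j+1}=R\circ P_j$ and $Q_{j+1}=R'\circ\widetilde Q$ have the
required properties. This proves the claim.

Now let $H=\min\{r,\lceil2/\eps\rceil\}$. By the Dirichlet theorem, there are
integers $j$ and $b$ with
$$
1\le j<H,\qquad ja\equiv b\pmod n,\qquad |b|\le n/H\le d-\eps n/2.
$$
In particular, $|b|+jm<d$. If $b\ge0$, then by~\eqref{eq:rel j} the polynomial
$P_j(X)-Q_j(X^{p^b})$ vanishes on $V$. If $b<0$, then $P_j(X^{p^{|b|}})-Q_j(X)$
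vanishes on a conjugate of $V$. In either case the degree is less than $p^d$, so
the polynomial is zero, and therefore $b=jt$. Thus $n\mid j(a-t)$. Since $j<r$,
we get $n\mid a-t$, which is impossible because $0<a-t<n$.
\end{proof}

\section{Cohomology of Hyperplane Complements}

We fix a prime $\ell\ne p$ and an isomorphism
$\overline{\mathbb Q}_\ell\simeq\mathbb C$. All cohomology groups are taken
over $\overline\F_p$. The first bound is proved by the method of
Katz~\cite{Katz2}.

\begin{lem}
\label{lem:Betti}
Let $U$ be the complement of at most $N$ hyperplanes in the affine space of
dimension $e$ over $\overline\F_p$. Let $\cL$ be a lisse sheaf of rank one on $U$,
of finite order prime to $p$. Then
$$
\sum_i\dim H_c^i(U,\cL)\le2^{N+e+1}.
$$
\end{lem}

\begin{proof}
By Poincar\'e duality we can consider $H^i$ instead of $H^i_c$. Let $B_e$ be the
supremum of $\sum_i\dim H^i(U,\cL)$ over all such $U$ and $\cL$, with $N$ fixed.
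We use three standard facts.
\begin{itemize}
\item Since $U$ is affine, $H^i(U,\cL)=0$ for $i>e$.
\item For a general hyperplane $\Pi$ and $i<e$, the restriction map
$H^i(U,\cL)\to H^i(U\cap\Pi,\cL)$ is injective. This is the affine Lefschetz
theorem, see~\cite[Corollary~3.4.1]{Katz1}.
\item Since the order of $\cL$ is prime to $p$, its Euler characteristic equals
that of $U$, see~\cite{Ill}.
\end{itemize}
By inclusion and exclusion, the Euler characteristic of $U$ has absolute value
at most $2^N$. Hence $\dim H^e(U,\cL)\le2^N+B_{e-1}$ and
$B_e\le2^N+2B_{e-1}$. As $B_0=1$, the bound follows.
\end{proof}

For a character $\chi$ of $\F_q^*$, let $\cL_\chi$ be the Kummer sheaf on the
affine line, extended by zero at the origin. Its trace function over a finite
extension $\K$ of $\F_q$ is $\chi\circ\mathrm{Nm}_{\K/\F_q}$, and we denote this
character by $\chi$ as well. It is nontrivial if the original character is.

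A bound on character sums over all extensions does not by itself bound
Frobenius eigenvalues, since eigenvalues from different degrees may cancel.
We avoid this difficulty by passing to pure constituents.

\begin{lem}
\label{lem:eigen}
Let $W$ be an $\F_q$-space of dimension $e+1$. Let $L_1,\ldots,L_N$ be linear
forms of type $(m,s)$ that span the dual of $W$, and let $\chi_1,\ldots,\chi_N$ be
nontrivial characters of $\F_q^*$ with trivial product. On the open set
$U=\{L_1\cdots L_N\ne0\}$ of the projective space $\PP(W)$, put
$$
\cL=\bigotimes_{i=1}^N(L_i/L_1)^*\cL_{\chi_i}.
$$
Then every eigenvalue of the geometric Frobenius of $\F_q$ on $H^*_c(U,\cL)$ has
absolute value at most $q^{e-m/2^{s+3}}$.
\end{lem}

\begin{proof}
In this proof the implied constants may depend on all the data, but not on the
finite extension $\K$ of $\F_q$. We put $\sigma=2^{-s-1}$.

The inclusion $j:U\to\PP(W)$ is affine, so $\cF=j_!\cL[e]$ is perverse, and it is
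mixed of weights at most $e$. Each of its simple constituents $\cP$ is pure of
some weight $w\le e$, see~\cite[4.1.3, 5.3.1 and 5.3.4]{BBD}. By the long exact
sequences, every eigenvalue on $H_c^*(U,\cL)$ occurs on $H^*(\PP(W),\cP)$ for some
$\cP$. So we fix one constituent $\cP$ and write $t_{\cP}$ for its trace function
over $\K$.

We divide $\PP(W)$ into strata according to the set $Z=\{i:L_i=0\}$. Consider a
nonempty stratum. Let $Y\subseteq W$ be the common kernel of the $L_i$ with
$i\in Z$, and let $c$ be its codimension. The stratum has dimension $e-c$.
On the open set
$$
O=\{L_i\ne0\text{ for all }i\notin Z\}\subseteq W\setminus\{0\},
$$
the pullback of $j_!\cL$ has the form $\cK\otimes\rho^*\cG$. Here
$\cK=\bigotimes_{i\notin Z}L_i^*\cL_{\chi_i}$ is lisse of rank one, $\rho$ is the
projection from $O$ onto its open image in $W/Y$, and
$\cG=\bigotimes_{i\in Z}L_i^*\cL_{\chi_i}$ is perverse up to a shift. The map
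$\rho$ is smooth with geometrically connected fibres. For such a map, every
subquotient of a shifted pullback of a perverse sheaf is again such a pullback,
see~\cite[4.2.6.2]{BBD}. Hence the pullback of $\cP$ to $O$ is
$\cK\otimes\rho^*\cQ$ for some complex $\cQ$.

The cone over our stratum is $\rho^{-1}(0)$. Thus, for $\K$-points $x$ of this cone,
\begin{equation}
\label{eq:trace}
t_\cP(x)=\tau_Z(\K)\prod_{i\notin Z}\chi_i(L_i(x)),
\end{equation}
where $\tau_Z(\K)$ does not depend on $x$. We also see that each cohomology sheaf
$\cH^u(\cP)$ has constant rank on the stratum. By perversity, it vanishes there
unless $u\le c-e$, and then its weights are at most $w+u\le c$. Therefore
\begin{equation}
\label{eq:tau}
\tau_Z(\K)\ll(\#\K)^{c/2}.
\end{equation}

We estimate the sum of the product in~\eqref{eq:trace} over the cone in two ways.
Trivially, it is at most $(\#\K)^{e+1-c}$ in absolute value. On the other hand, we
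can apply Lemma~\ref{lem:vN} to $W\otimes\K$, taking $f_i=\chi_i$ for $i\notin Z$
and the indicator function of $\{0\}$ for $i\in Z$. The forms indexed by $I_0$ are
independent, so $\#(Z\cap I_0)\le c$. By~\eqref{eq:Gowers}, the sum is
$O((\#\K)^{e+1-\sigma(m-c)})$. Dividing by $\#\K-1$ and using~\eqref{eq:tau}, we
find that the stratum contributes
$$
O\left((\#\K)^{e+c/2-\max\{c,\,\sigma(m-c)\}}\right)
$$
to the sum of $t_\cP$. Considering the cases $c\ge\sigma m/2$ and $c<\sigma m/2$,
we see that the exponent is at most $e-\sigma m/4$.

We sum over the strata and apply the Grothendieck trace formula. For every
$h\ge1$ we obtain
\begin{equation}
\label{eq:power}
\sum_u(-1)^u\sum_{\omega}\omega^h\ll q^{h(e-\sigma m/4)},
\end{equation}
where $\omega$ runs over the eigenvalues on $H^u(\PP(W),\cP)$, with multiplicity.
Since $\PP(W)$ is proper, the theorem of Deligne~\cite{Del}, see
also~\cite[5.1.14]{BBD}, gives $|\omega|=q^{(w+u)/2}$. So no eigenvalue occurs in
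two different degrees, and the generating function of the left side
of~\eqref{eq:power} has a pole at each $1/\omega$. Now~\eqref{eq:power} implies
that $|\omega|\le q^{e-\sigma m/4}$.
\end{proof}

\section{Preliminary Estimates}

We begin with double sums over cosets of a subspace.

\begin{lem}
\label{lem:subspace}
There are $p_1(\eps)$ and $\gamma=\gamma(\eps)>0$ such that the following holds for
$p\ge p_1(\eps)$. Let $V\subseteq\F_q$ be a subspace with $\#V\ge q_0q^\eps$, and let
each of the functions $f$ and $g$ be supported on a coset of $V$. Then
$$
\sum_{a,b\in\F_q}f(a)g(b)\chi(a+b)\ll q^{-\gamma}\,\#V\,\|f\|_2\|g\|_2.
$$
\end{lem}

\begin{proof}
Enlarging $V$ by at most two dimensions, we can assume that $f$ and $g$ are
supported on $V$. We can also assume that $n\ge20/\eps^2$, since otherwise $q\ll1$.
For the matrix $A=(\chi(a+b))_{a,b\in V}$, the fourth power of the operator norm
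is at most $\mathrm{Tr}\,(AA^*)^2=\#V\cdot T$, where
$$
T=\sum_{x\in W_0}\chi(x_1x_4)\overline\chi(x_2x_3),\qquad
W_0=\{x\in V^4:x_1+x_4=x_2+x_3\}.
$$
So it suffices to show that
\begin{equation}
\label{eq:T}
|T|\le q^{-4\gamma}(\#V)^3.
\end{equation}

Let $W=W_0\otimes_{\F_p}\F_q$, of dimension $e+1=3\dim V$. For $1\le u\le4$ and
$0\le i<n$, let $L_{u,i}$ be the linear form on $W$ that extends the map
$x\mapsto x_u^{p^i}$. These $4n$ forms span the dual of $W$. We put
$m=\lfloor\eps^2n/10\rfloor$. For each $u$ we cut the range of $i$ into
consecutive blocks of length $m$, the last one being possibly shorter, and we
let $I_0$ be the first block with $u=1$. The forms in $I_0$ and in any one other
block are independent. For a block with $u=1$ this is Lemma~\ref{lem:blocks}. For
a block with $u\ne1$ it holds because $(x_1,x_u)$ runs over all of $V^2$ and
$m\le\dim V$. Thus the forms have type $(m,s)$ with $s=4\lceil n/m\rceil-1$.
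Since $m\ge\eps^2n/20$, there is $\gamma>0$, depending only on $\eps$, with
\begin{equation}
\label{eq:gamma}
m/2^{s+3}\ge8\gamma n.
\end{equation}

The complement $U$ of the hyperplanes $L_{u,i}=0$ in $\PP(W_0)$ is defined over
$\F_p$. So is the map $x\mapsto x_1x_4/(x_2x_3)$ from $U$ to the torus
$\mathrm{Res}_{\F_q/\F_p}\mathbb G_m$, whose group of $\F_p$-points is $\F_q^*$.
The Lang isogeny attaches to $\chi$ a lisse sheaf of rank one on this torus,
of order dividing $q-1$. Its trace function over a finite extension $\K$ of $\F_p$ is
the composition of $\chi$ with the norm $(\F_q\otimes_{\F_p}\K)^*\to\F_q^*$,
see~\cite[Section~1]{DelTrig}. Let $\cL$ be its pullback to $U$. By the trace formula,
\begin{equation}
\label{eq:T trace}
T=(p-1)\sum_j(-1)^j\,\mathrm{Tr}\left(\mathrm{Frob}_p\mid H^j_c(U,\cL)\right).
\end{equation}

If $\K\supseteq\F_q$, then the map $x\otimes z\mapsto(x^{p^i}z)_{0\le i<n}$
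identifies $\F_q\otimes_{\F_p}\K$ with $\K^n$, and the norm becomes
$$
(z_0,\ldots,z_{n-1})\mapsto\prod_{i=0}^{n-1}\mathrm{Nm}_{\K/\F_q}(z_i)^{p^{n-i}}.
$$
Hence, over all such $\K$, the sheaf $\cL$ has the same trace function as the sheaf
of Lemma~\ref{lem:eigen} built from the forms $L_{u,i}$ and the nontrivial characters
$\chi^{\pm p^{n-i}}$, with the plus sign for $u=1,4$ and the minus sign for $u=2,3$.
By the Chebotarev theorem, the two sheaves are isomorphic over $\F_q$.

Since $\mathrm{Frob}_q=\mathrm{Frob}_p^n$, Lemma~\ref{lem:eigen}
and~\eqref{eq:gamma} show that all eigenvalues in~\eqref{eq:T trace} have absolute
value at most $p^e q^{-8\gamma}$. By Lemma~\ref{lem:Betti} there are at most
$2^{7n}$ of them. Therefore
$$
|T|\le2^{7n}q^{-8\gamma}(\#V)^3,
$$
which gives~\eqref{eq:T} as soon as $p^{4\gamma}\ge2^7$.
\end{proof}

For a function $\mu$ on $\F_q$ we define
$$
\|\mu\|_\chi=\max_{y\in\F_q}\Bigl|\sum_{x\in\F_q}\mu(x)\chi(x+y)\Bigr|.
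$$
This is a seminorm, and
\begin{equation}
\label{eq:seminorm}
\|\mu\|_\chi\le\|\mu\|_1,\qquad\|\mu*\nu\|_\chi\le\|\mu\|_\chi\|\nu\|_1.
\end{equation}
We now show that, up to an error which is small in this seminorm, a convolution is
spread over a larger set than its factors.

\begin{lem}
\label{lem:flat}
Let $p\ge p_1(\eps/2)$. There is $\eta=\eta(p,\eps)\in(0,\eps)$ such that for any
$M\ge q_0q^\eps$ and $\mu,\nu\in\cM(M)$ there exists $\lambda\in\cM(Mq^\eta)$ with
$$
\|\mu*\nu-\lambda\|_\chi\ll q^{-\eta}.
$$
\end{lem}

\begin{proof}
We can assume that $q$ is large in terms of $p$ and $\eps$, as otherwise we take
$\lambda=0$. Let $\gamma=\gamma(\eps/2)$ and $\beta=\min\{\gamma/5,\eps/2\}$. We call
a coset of a subspace $V$ {\it admissible\/} if $Mq^{-\beta}\le\#V\le Mq^\beta$.

As long as the remaining part of $|\mu|$ has mass at least $q^{-\beta}$ on some
admissible coset, we split off the restriction to this coset. We arrive at a
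decomposition
$$
\mu=\mu_0+\mu_1+\dots+\mu_J,\qquad J\le q^\beta,
$$
with disjoint supports. For $j\ge1$ the function $\mu_j$ is supported on an
admissible coset of a subspace $V_j$, while $f=|\mu_0|$ has mass less than
$q^{-\beta}$ on every admissible coset.

First we treat $\mu_0$. Let $K=q^{\beta/C_1}$, where $C_1\ge1$ is sufficiently large
in terms of $p$. We claim that
\begin{equation}
\label{eq:energy}
\|f*f\|_2^2\le\frac1{KM}.
\end{equation}
Suppose that this fails. Let $\cA=\{x:f(x)\ge1/(16KM)\}$, so that $\#\cA\le16KM$, and
let $f_1$ be the restriction of $f$ to $\cA$. Then $\|f-f_1\|_2^2\le1/(16KM)$, and
$$
\|f_1*f_1\|_2\ge\|f*f\|_2-2\|f-f_1\|_2\ge\tfrac12(KM)^{-1/2}.
$$
Since $f_1\le1/M$, we obtain
$$
(\#\cA)^3\ge E(\cA)\ge\frac{M^3}{4K}\ge\frac{(\#\cA)^3}{2^{14}K^4}.
$$
By Lemma~\ref{lem:PFR}, there is a coset of size at most $16KM$ that contains at least
$K^{-O(1)}M$ elements of $\cA$, with an exponent depending only on $p$. If $C_1$ is
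large enough, then this coset is admissible and $f$ has mass at least $q^{-\beta}$
on it. This contradiction proves~\eqref{eq:energy}.

By the Parseval identity and the Cauchy inequality,
$$
\|\mu_0*\nu\|_2^2\le\bigl\|f*|\nu|\bigr\|_2^2\le\|f*f\|_2\,\bigl\||\nu|*|\nu|\bigr\|_2
\le K^{-1/2}M^{-1}.
$$
Let $\lambda_0$ be the restriction of $\mu_0*\nu$ to the set where its absolute value
is at most $K^{-1/4}M^{-1}$. Then
\begin{equation}
\label{eq:err0}
\|\mu_0*\nu-\lambda_0\|_1\le K^{-1/4}.
\end{equation}

Next, let $1\le j\le J$. We call a coset of $V_j$ {\it heavy\/} if $|\nu|$ has mass at
least $q^{-2\beta}$ on it. There are at most $q^{2\beta}$ heavy cosets. Let $\nu_j$ be
the restriction of $\nu$ to the complement of their union, and put
$\lambda_j=\mu_j*\nu_j$. Then $\|\lambda_j\|_\infty\le q^{-2\beta}M^{-1}$. We have
$\#V_j\ge q_0q^{\eps/2}$ and $\|\mu\|_2,\|\nu\|_2\le M^{-1/2}$. So
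Lemma~\ref{lem:subspace}, applied to a translate of $\mu_j$ and to the restriction of
$\nu$ to each heavy coset, yields
\begin{equation}
\label{eq:errj}
\|\mu_j*\nu-\lambda_j\|_\chi\ll q^{2\beta}q^{-\gamma}\,\#V_j\,M^{-1}\le q^{3\beta-\gamma}.
\end{equation}

Finally, let $\lambda=\lambda_0+\dots+\lambda_J$. Then $|\lambda|\le|\mu|*|\nu|$, so
$\|\lambda\|_1\le1$, and
$$
\|\lambda\|_\infty\le(K^{-1/4}+q^{-\beta})M^{-1}.
$$
By~\eqref{eq:err0} and~\eqref{eq:errj}, we have
$\|\mu*\nu-\lambda\|_\chi\ll K^{-1/4}+q^{-\beta}$. Thus we can take $\eta=\beta/(5C_1)$.
\end{proof}

\section{Sums over Three Sets}

One application of Lemma~\ref{lem:flat} takes two sets of size slightly below
$q^{1/2}$ into the range~\eqref{eq:Kar range}.

\begin{thm}
\label{thm:three}
There is an absolute constant $p_0$ such that for every prime $p\ge p_0$ there is
$\delta=\delta(p)>0$ with the following property. For any $\eps>0$ there is
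$\kappa=\kappa(p,\eps)>0$ such that, for all odd $n$, all nontrivial characters $\chi$
of $\F_q^*$, where $q=p^n$, and all sets with
$$
\#\cA_1,\ \#\cA_2\ge q^{1/2-\delta}\qquad\text{and}\qquad\#\cA_3\ge q^\eps,
$$
we have
$$
S(\cA_1,\cA_2,\cA_3)\ll q^{-\kappa},
$$
uniformly in the weights.
\end{thm}

\begin{proof}
We take $p_0=p_1(1/24)$ and $\delta=\eta/2$, where $\eta=\eta(p,1/12)$ is as in
Lemma~\ref{lem:flat}. Since $n$ is odd, we have $q_0\le q^{1/3}$, and so
$M=q^{1/2-\delta}$ satisfies $M\ge q_0q^{1/12}$.

Let $\mu_i$ be equal to $\alpha_i/\#\cA_i$ on $\cA_i$ and to zero elsewhere. Then
$\mu_1,\mu_2\in\cM(M)$. By Lemma~\ref{lem:flat}, there is
$\lambda\in\cM(q^{1/2+\delta})$ such that
$$
S(\cA_1,\cA_2,\cA_3)=\sum_{x\in\F_q}\lambda(x)\,\E_{c\in\cA_3}\,\alpha_3(c)\chi(x+c)
+O(q^{-\eta}).
$$
For $h=\lceil1/\eps\rceil$ we have $(\#\cA_3)^h\ge q$. Hence, by Lemma~\ref{lem:Kar}, the
sum on the right is $O(q^{-\delta/2h})$, and we can take $\kappa=\delta/2h$.
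\end{proof}

The condition on $n$ is necessary. For even $n$ one can take all three sets to be the
subfield of size $q^{1/2}$, and $\chi$ to be trivial on its nonzero elements.

Theorem~\ref{thm:three} also gives information about double sums. Let $\cA_1$ and
$\cA_2$ be as in the theorem. Then, for large $q$, the bound
$$
\Bigl|\sum_{a\in\cA_1}\sum_{b\in\cA_2}\chi(a+b+c)\Bigr|\le q^{-\kappa/2}\,\#\cA_1\#\cA_2
$$
holds for all but at most $q^\eps$ shifts $c\in\F_q$. Otherwise we obtain a
contradiction by taking $\cA_3$ to be the set of exceptional shifts and choosing
$\alpha_3$ to align the arguments of the sums.

\section{Sums over Many Sets}

Repeated use of Lemma~\ref{lem:flat} reaches all sizes that are not excluded by
subfields.

\begin{thm}
\label{thm:many}
For any $\eps>0$ there is $p_0(\eps)$ such that for every prime $p\ge p_0(\eps)$ there
are $k_0=k_0(p,\eps)$ and $\kappa=\kappa(p,\eps)>0$ with the following property. For all
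$n\ge2$, all nontrivial characters $\chi$ of $\F_q^*$, where $q=p^n$, all $k\ge k_0$ and
all sets with
$$
\#\cA_i\ge q_0q^\eps,\qquad i=1,\ldots,k,
$$
we have
$$
S(\cA_1,\ldots,\cA_k)\ll q^{-\kappa},
$$
uniformly in the weights.
\end{thm}

\begin{proof}
We take $p_0(\eps)=p_1(\eps/2)$ and let $\eta=\eta(p,\eps)$. Put $M=q_0q^\eps$. The
functions $\mu_i$, defined as in the proof of Theorem~\ref{thm:three}, belong to $\cM(M)$.

We claim that for each $j\ge0$ the convolution of any $2^j$ members of $\cM(M)$ differs
from a member of $\cM(Mq^{j\eta})$ by $O(2^jq^{-\eta})$ in the seminorm $\|\cdot\|_\chi$.
This is trivial for $j=0$. To pass from $j$ to $j+1$, we split the factors into two
halves and use~\eqref{eq:seminorm} to replace each half by its approximation. We then
apply Lemma~\ref{lem:flat} with $Mq^{j\eta}$ in place of $M$. The new error is at most
twice the old one plus $O(q^{-\eta})$, which proves the claim.

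Now let $j=\lceil2/\eta\rceil$ and $k_0=2^j$. Every $\lambda\in\cM(Mq^{j\eta})$ satisfies
$\|\lambda\|_1\le q\|\lambda\|_\infty\le q^{-1}$. Using~\eqref{eq:seminorm} once more,
we conclude that
$$
|S(\cA_1,\ldots,\cA_k)|\le\|\mu_1*\dots*\mu_{k_0}\|_\chi\ll q^{-\eta},
$$
as required.
\end{proof}

The factor $q_0$ cannot be replaced by $q_0q^{-c}$ for any fixed $c>0$. Indeed, if all
$\cA_i$ equal the largest proper subfield and $\chi$ is trivial on its nonzero elements,
then the unweighted sum is $1-1/q_0$ for every $k$.

The indicator function of the primitive elements is a linear combination of characters
whose coefficients have absolute values summing to $q^{o(1)}$. Hence, under the
conditions of either theorem, the proportion of tuples $(a_1,\ldots,a_k)$ for which
$a_1+\dots+a_k$ is a primitive element of $\F_q$ is
$$
\frac{\varphi(q-1)}{q-1}+O\left(q^{-\kappa/2}+(\#\cA_1)^{-1}\right),
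$$
where $\varphi$ is the Euler function.

\section{Comments}

The size of $p$ is used only at the end of the proof of Lemma~\ref{lem:subspace}, to
absorb the factor $2^{7n}$. A proof of~\eqref{eq:T} in any given characteristic would
extend both theorems to that characteristic. Some estimate of this kind is unavoidable,
as Theorem~\ref{thm:many} contains a bound for sums over arbitrary subspaces.

The dependence of $\delta$ and $k_0$ on $p$ comes from Lemma~\ref{lem:PFR}. For prime
fields, the analogue of Theorem~\ref{thm:many} would imply that every interval of length
$p^\eps$ contains a quadratic non-residue for large $p$.

Finally, our argument gains only by adding sets together until Lemma~\ref{lem:Kar} or
Lemma~\ref{lem:subspace} applies. It gives no saving for two arbitrary sets of size
$q^{1/2}$ and a prescribed shift, and that problem remains open.

\end{document}
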